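# Pratt trees over finite fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the limiting distribution of the height of the Pratt tree of a random prime of degree $n$ in $\mathbb F_q[t]$, for every fixed $q$ larger than an absolute constant. The height is $e\log n-\frac32\log\log n$ plus a discretized, randomly shifted Gumbel variable, and it has exponential tails uniformly in $n$. This proves the polynomial form of a conjecture of Ford, Konyagin and Luca. We also show that, over every finite field, the prime factors of $P-1$ follow the Poisson–Dirichlet law.

## 1. Introduction

A Pratt tree grows downward from a prime $p$. The children of $p$ are the prime factors of $p-1$, each child produces children by the same rule, and the process stops at $2$. The height $H(p)$ of this tree is the length of the longest prime chain ending at $p$.

There is a natural random model for the tree. Let $U_1,U_2,\dots$ be independent and uniform on $[0,1]$, and put $G_i=(1-U_1)\cdots(1-U_{i-1})U_i$. In the *Poisson–Dirichlet branching random walk*, the children of each particle are displaced from it by an independent copy of $(-\log G_i)_{i\ge1}$. Write $S(v)$ for the position of a particle $v$, $|v|$ for its generation, and $M_k=\min_{|v|=k}S(v)$. Addario-Berry and Ford [1] showed that $M_k-b_k$ has uniformly exponential tails, where
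$$b_k=\frac ke+\frac3{2e}\log(k+1).$$
Aïdékon [2] found its limit law in terms of the almost surely positive variable
$$Z=\lim_{k\to\infty}\sum_{|v|=k}(eS(v)-k)\,e^{k-eS(v)}.$$

On the strength of this model, Ford, Konyagin and Luca [4] conjectured that $H(p)=e\log\log p-\frac32\log\log\log p+E(p)$, where $E(p)$ has an exponential upper tail and a doubly exponential lower tail. They proved that $\log\log p\ll H(p)\le(\log p)^{0.9503}$ for almost all $p$. OpenAI [9] recently established the Poisson–Dirichlet law for the factors of $p-1$. That result describes the first generation of the tree. The height, however, is decided by very rare lines of descent passing through unboundedly many generations.

In this paper we treat the whole tree, with $\mathbb Z$ replaced by $\mathbb F_q[t]$. A *prime* is a monic irreducible polynomial. The children of a prime $P$ are the primes $Q\mid P-1$ with $\deg Q<\deg P$. (The degree condition matters only when $P-1$ is itself prime, and it makes the tree finite.) Let $H(P)$ be the height, with leaves having height $0$. Let $\mathbb P_n$ be the uniform measure on primes of degree $n$, and put
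$$a_n=e\log n-\tfrac32\log\log n.$$

**Theorem 1.1.** *There is an absolute constant $q_0$ such that for every prime power $q\ge q_0$ there is $c_q>0$ for which, as $n\to\infty$ and uniformly in integers $k$,*
$$\mathbb P_n\{H(P)<k\}=\mathbb E\exp\bigl(-c_qZe^{-(k-a_n)}\bigr)+o(1).$$

**Remark 1.** The field is fixed and its characteristic is arbitrary. No unproved hypothesis is used.

**Remark 2.** We do not prove the conjecture over $\mathbb Z$. There the analog of Proposition 4.1, with any decay rate $e^{-\beta k}$, $\beta>1$, would give $H(p)\le(1/\beta+o(1))\log p$ for *every* prime. We know of no improvement on the trivial constant $1/\log2$.

**Theorem 1.2.** *For $q\ge q_0$ there is $c'>0$ such that, for all $n\ge3$ and $z\ge0$,*
$$\mathbb P_n\{H(P)\ge a_n+z\}\ll_q(1+z)e^{-z},\qquad \mathbb P_n\{H(P)\le a_n-z\}\ll_q e^{-c'z}.$$

The two theorems give the mean height and the conjectured shape of both tails.

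**Corollary 1.3.** *For $q\ge q_0$, the height has mean $a_n+O_q(1)$ and variance $O_q(1)$. For each $z\ge0$ and all $n\ge n_0(q,z)$,*
$$\mathbb P_n\{H(P)\ge a_n+z\}\gg_q e^{-z},\qquad \mathbb P_n\{H(P)\le a_n-z\}\ll_q\exp(-e^{z/7}).$$

*Proof.* The moment bounds follow from Theorem 1.2. Since $Z>0$, we have $1-\mathbb Ee^{-yZ}\gg y$ for bounded $y>0$. By [4] (see [1, Section 1]), $\mathbb P\{M_k\ge b_k+x\}\le\exp(-e^{x/2-O(1)})$. By [2], the left side tends to $\mathbb E\exp(-CZe^{ex})$ for a constant $C>0$. Hence $\mathbb Ee^{-yZ}\ll\exp(-y^{1/6})$. Now apply Theorem 1.1. ∎

To pass from one generation to the next we need a Poisson–Dirichlet law in which the test function may depend on the prime factors themselves, and not only on their degrees.

**Theorem 1.4.** *There is an absolute $c>0$ such that the following holds for every $q$. Let $v$ be a function from the primes to $[0,1]$ that vanishes in degrees at most $n^{3/4}$. Let $\bar v(y)$ be its mean over the primes of degree $\lceil y\rceil$. Then for $n-1<x\le n$,*
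$$\mathbb E_n\prod_{Q\mid P-1}(1-v(Q))=\mathbb E\prod_{i\ge1}\bigl(1-\bar v(xG_i)\bigr)+O_q(n^{-c}).$$

In particular, the degrees of the factors of $P-1$, divided by $n$, have the Poisson–Dirichlet limit law. Statistics of this kind were known for fixed $n$ and $q\to\infty$ [3]. For large fixed $q$, Sawin [11] obtained a level of distribution for the primes close to, but less than, $1$. Sawin and Shusterman [12] proved the twin prime conjecture over certain fields.

Our proof of Theorem 1.4 follows the plan of the Type II estimate in [9], which has roots in [13], [6] and [10]. From [9] we take the reduction to a determinant equation, the padding by auxiliary primes, the subtraction of major arcs and the removal of thin lattices. The long trace expansion of [9] is replaced by a short argument. We make one marking prime much larger than the others and condition on the small ones, which leaves a random submatrix of the kind studied in [14].

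The paper is organized as follows. Section 2 fixes notation and Section 3 collects some basic estimates. In Section 4 we bound the number of long prime chains. Section 5 contains the bilinear estimate, from which Theorem 1.4 is deduced in Section 6. In Section 7 we sharpen the bound on long chains. Theorems 1.1 and 1.2 are proved in Sections 8 and 9.

## 2. Notation

Let $\mathbb A=\mathbb F_q[t]$ and $|f|=q^{\deg f}$. Write $\mathcal M_n$ and $\mathcal P_n$ for the monic polynomials and the primes of degree $n$. The letters $\ell,p,P,Q$ denote primes, and $\mu,\Lambda,\varphi,\omega$ are the usual arithmetic functions. Put
$$u_k(n)=\mathbb P_n\{H(P)\ge k\}.$$
For a prime $x$, let $\nu_r(x)$ be the proportion of $m\in\mathcal M_r$ for which $mx+1$ is prime. Set $\nu_r(x)=0$ if $x$ is not prime.

The letter $C$ denotes an absolute constant, not always the same. Implied constants are independent of $q$ in Sections 2–4, and may depend on $q$ and other fixed parameters afterwards. We often use the standard bounds
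$$\prod_{a<\deg\ell\le b}\Bigl(1-\frac1{|\ell|}\Bigr)\asymp\frac{a+1}{b+1},\qquad\sum_{\ell\mid f}\frac1{|\ell|}\le\log\log(3+\deg f)+O(1),$$
and the exact equidistribution of $\mathcal M_r$ modulo any polynomial of degree at most $r$.

## 3. Some basic estimates

**Lemma 3.1.** *Let $\mathcal L$ be a set of primes of degree at most $y$, and for $\ell\in\mathcal L$ let $\Omega_\ell$ be a set of at most $j$ classes modulo $\ell$. For squarefree products $g$ of these primes, define $\Omega_g$ by the Chinese remainder theorem. There are weights $|\lambda_g|\le3^{\omega(g)}$, supported on $\deg g\le4jy$, such that $W(f)=\sum_g\lambda_g1_{f\in\Omega_g}$ is nonnegative, is at least $1$ if $f$ avoids every $\Omega_\ell$, and has mean at most $2\prod_\ell(1-|\Omega_\ell|/|\ell|)$.*

*Proof.* We may assume that no $\Omega_\ell$ contains every class. Selberg's weights give the mean $1/\sum_{\deg g\le2jy}h(g)$, where $h(\ell)=|\Omega_\ell|/(|\ell|-|\Omega_\ell|)$. If $g$ is chosen with probability proportional to $h(g)$, then $\mathbb E\deg g\le jy$. Markov's inequality completes the proof. ∎

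The next lemma follows at once.

**Lemma 3.2.** *(a) We have $\nu_r(Q)\ll1/r$.*

*(b) Let $Q$ be a prime or $1$, and let $1\le a<b\le r/8$. The proportion of $m\in\mathcal M_r$ such that $mQ+1$ is prime and $m$ has no prime factor of degree in $(a,b]$ is $O(a/(br))$.*

*(c) Let $f_ix+g_i$, $1\le i\le j$, be linear forms with $\Delta=\prod_i f_i\prod_{i<i'}(f_ig_{i'}-f_{i'}g_i)\ne0$. The proportion of $x\in\mathcal M_r$ at which all of them are primes of degree at least $r$ is $\ll_j\bigl(r^{-1}\exp\sum_{\ell\mid\Delta}|\ell|^{-1}\bigr)^j$.*

Bound (a) can be improved when $Q$ is random.

**Lemma 3.3.** *Let $\mathcal L$ be a set of primes with degrees in $(r,y]$, where $1\le r<y$, and put $V=\prod_{\ell\in\mathcal L}(1-1/|\ell|)$. Let $x$ be a random monic polynomial of degree at least $y$. Suppose that $x$ is within $q^{-9y}$ of uniform, in total variation, modulo every squarefree $g$ with $\deg g\le8y$ and all prime factors in $\mathcal L$. Then*
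$$\mathbb E\bigl(\nu_r(x)-CV/r\bigr)_+\ll y^{11}q^{-r/3}.$$

*Proof.* Apply Lemma 3.1 with $\Omega_\ell=\{0\}$. Let $W_1$ be the weight for the primes of degree at most $r/100$. Let $W_2$ be the weight for $\mathcal L$, with mean $V'\le2V$. For prime $x$, the number $\nu_r(x)$ is at most the average over $m$ of $(W_1W_2)(mx+1)$. Expanding $W_1$ gives
$$\nu_r(x)\le\frac{CV}r+\sum_{\substack{g\ \mathrm{squarefree}\\ \deg g\le r/25}}3^{\omega(g)}\sum_{a\bmod g}\Bigl|q^{-r}\sum_{m\equiv a\ (g)}\bigl(W_2(mx+1)-V'\bigr)\Bigr|.$$

Suppose first that $x$ is exactly uniform. If $m\ne m'$, no prime of $\mathcal L$ divides $mm'(m-m')$. So the covariance of $W_2(mx+1)$ and $W_2(m'x+1)$ is
$$-\sum_{(g,g')\ne1}\frac{\lambda_g\lambda_{g'}}{|gg'|}\ll y^6q^{-r}.$$
The variance is $\ll\prod_{\ell}(1+15/|\ell|)\ll y^{15}$. The failure of uniformity changes each of these by $O(y^6q^{8y-9y})$. Thus each expression in absolute values has mean square $O(y^{15}q^{-r})$. Summing over $g$ and $a$ finishes the proof. ∎

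Fix a monic $g$. Let $[f]_j$ record the class of a monic $f$ modulo $g$ together with the $j$ coefficients following its leading one. This is a multiplicative map to a finite commutative monoid $\mathcal S_j$, and characters of $\mathcal S_j^\times$ are called Hayes characters. For a nontrivial such character $\chi$, Weil's theorem (see [5, Section 2]) gives
$$\Bigl|\sum_{f\in\mathcal M_d}\Lambda(f)\chi(f)\Bigr|\le yq^{d/2},\qquad y=\deg g+j.\tag{3.1}$$

**Lemma 3.4.** *For nontrivial $\chi$, the sums of $\chi$ and of $\mu\chi$ over $\mathcal M_r$ have absolute value at most $q^{3r/4}e^{C\sqrt y}$. If $\deg g\le h$ and $h\ge1$, the sum of $\mu(f)$ over $f\in\mathcal M_r$ with any prescribed $[f]_h$ has absolute value at most $q^{3r/4+Ch}$.*

*Proof.* On $|u|=q^{-3/4}$ we have $|\log L(u,\chi)|\le\sum_d\min(q^{d/4},yq^{-d/4})\ll\sqrt y$. Now use Cauchy's formula. For the last assertion, write a squarefree $f$ as $(f,g)f'$, so that $f'$ is coprime to $g$, and expand in characters. The trivial character has generating function $(1-qu)\prod_{\ell\mid g}(1-u^{\deg\ell})^{-1}$, which is at most $q^{Ch}$ on the same circle. ∎

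## 4. Randomly sampled prime chains

**Proposition 4.1.** *There is an absolute $C_0$ such that, if $q$ exceeds an absolute constant, then $u_k(n)\ll n^{C_0}e^{-2k}$ for all $n$ and $k$.*

Fix positive integers $r_1,\dots,r_k$ and put $s_i=r_1+\dots+r_i$. Starting from a prime $P_0$, define $P_i=m_iP_{i-1}+1$, where the $m_i\in\mathcal M_{r_i}$ are independent and uniform. Let $p(r_1,\dots,r_k)$ be the supremum over $P_0$ of the probability that every $P_i$ is prime. This quantity is submultiplicative under concatenation.

Lemma 3.2(a) bounds it by $\prod_i C/r_i$. The next lemma shows that earlier multipliers help to sieve later terms.

**Lemma 4.2.** *If $J\ge2$, $k\le J$ and $q$ is large in terms of $J$, then*
$$p(r_1,\dots,r_k)\le\prod_{i=1}^k\frac{C\log J}{\sqrt{r_is_i}}.$$

*Proof of Proposition 4.1.* Let $J$ be even, put $\kappa=J/16$, and consider a sequence with $s_k\le n$. Divide the indices into consecutive groups of size $J/2$, the last possibly shorter. Let $t_b$ be the sum of the $r_i$ in group $b$, with $t_0=1$. For $i$ in group $b$, let $\tau_i$ be $t_{b-1}$ plus the sum of the $r_j$ with $j\le i$ in that group.

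Adjacent groups can be paired off in two ways. Apply Lemma 4.2 to both pairings and take the geometric mean. This gives
$$p(r_1,\dots,r_k)\le\prod_i\frac{C\log J}{r_i}\Bigl(\frac{r_i}{\tau_i}\Bigr)^{1/4}.$$
Within group $b$ we have $r_i/\tau_i\le t_b/(t_{b-1}+t_b)$ and $\prod(1-r_i/\tau_i)=t_{b-1}/(t_{b-1}+t_b)$. So for a full group,
$$\prod(r_i/\tau_i)^{1/8}\le(t_b/t_{b-1})^\kappa\prod(1-r_i/\tau_i)^\kappa.$$
For the last group this holds trivially with $t_b$ replaced by $t_{b-1}+t_b$. The ratios telescope, and so
$$p(r_1,\dots,r_k)\le(n+1)^\kappa\prod_i\frac{C\log J}{r_i}\Bigl(\frac{r_i}{\tau_i}\Bigr)^{1/8}\Bigl(1-\frac{r_i}{\tau_i}\Bigr)^\kappa.$$

Now sum over $r_k,r_{k-1},\dots,r_1$ in turn. Since $\tau_i-r_i$ depends only on earlier terms, each sum is at most
$$C\log J\int_0^\infty y^{-7/8}(1+y)^{-\kappa-1/8}\,dy\ll J^{-1/8}\log J.$$
This is at most $e^{-2}$ for a suitable absolute $J$. Every $P\in\mathcal P_n$ with $H(P)\ge k$ ends such a chain, so there are at most $q^n(n+1)^\kappa e^{-2k}$ of them. ∎

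*Proof of Lemma 4.2.* Cut the sequence before each $i$ with $r_i\ge s_{i-1}$. The partial sums within a piece are at least half of the original ones. By submultiplicativity we may therefore assume that $s_k\le2^JR$, where $R=r_1$.

Suppose first that $R$ is large in terms of $J$ and that some $r_i\le\sqrt R$. Fix $m_2,\dots,m_k$. The $P_i$ are then pairwise nonproportional linear forms in $m_1$. Apart from a power of $P_0$, the polynomial $\Delta$ of Lemma 3.2(c) has degree $O_J(R)$. The probability is thus $\ll_J(\log R/R)^k$. This suffices, since $\prod(r_is_i)^{-1/2}\gg_JR^{-k+1/4}$.

In the remaining case, $s_k\ll_Jr_i^2$ for every $i$. Fix $P_0$ and let $p_i$ be the probability that $P_1,\dots,P_i$ are prime. We show that
$$p_i\le\frac{C\log J}{\sqrt{r_is_i}}\,p_{i-1}+q^{-r_i/4}.\tag{4.1}$$
For large $q$ we have $q^{-r_i/4}\le s_k^{-J}$, so the lemma then follows by induction.

For $i=1$, (4.1) is Lemma 3.2(a). Otherwise write $r=r_i$, $s=s_{i-1}$ and $x=P_{i-1}$. Arrange $r_1,\dots,r_{i-1}$ as $\rho_1\ge\rho_2\ge\cdots$, and choose $N$ with $N\rho_N\ge s/(1+\log J)$. We claim that
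$$p_i\le(CV/r)\,p_{i-1}+q^{-r/4}$$
for each of the three values
$$V=1,\qquad V=\frac r{\rho_1},\qquad V=\frac{\max(\rho_1,r)}{N\rho_N}.$$
The least of these is $\ll(r\log J/s_i)^{1/2}$, so the claim gives (4.1).

The first value is Lemma 3.2(a), which also covers the other two unless they are small. For those we use Lemma 3.3. We will omit $O(s)$ primes of degree greater than $r$ from $\mathcal L$. Since $s\ll_Jr^2$ and $q$ is large, this changes the product over $\mathcal L$ by a bounded factor.

For the second value, choose $j<i$ with $r_j=\rho_1$ and condition on all multipliers except $m_j$. We may assume that $P_{j-1}$ is prime. Then $x=fm_j+f'$, where $f=P_{j-1}m_{j+1}\cdots m_{i-1}$. Take $y=\rho_1/8$, and let $\mathcal L$ consist of the primes of degree in $(r,y]$ not dividing $f$. The required uniformity is exact.

For the third value, condition on all but the $N$ earlier multipliers of largest degree. Between two consecutive random multiplications, the chain applies a fixed affine map with nonzero constant term. Take $y=N\rho_N/300$. Let $\mathcal L$ consist of the primes of degree in $(\max(\rho_1,r),y]$ that divide neither these constant terms nor the fixed multipliers.

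Let $g$ be as in Lemma 3.3. All multipliers are units modulo $g$. On the mean-zero subspace of $L^2(\mathbb A/g)$, let $\Pi$ be the projection onto functions invariant under units. By Lemma 3.4, each random multiplication acts as an operator within $q^{-\rho_N/5}$ of $\Pi$.

If $T$ is one of the intervening affine maps, then $\|\Pi T\Pi\|\le q^{-\rho_1}$. Indeed, on all of $L^2$ the operator $\Pi T\Pi$ is a tensor product over $\ell\mid g$ of operators whose nonzero eigenvalues are $1$ (on constants) and $-1/(|\ell|-1)$. So two consecutive random multiplications contract by a factor $q^{-\rho_N/6}$. The distance of $x$ from uniform is therefore at most $|g|^{1/2}q^{-N\rho_N/18}\le q^{-9y}$, as required. ∎

## 5. A bilinear estimate

In this section $q$ is arbitrary, $K\ge1$ and $\eta>0$ are fixed, and $n$ is large. Choose degrees
$$n^\eta\le d_1<\dots<d_K\le n^{1/500},\qquad n^{1/40}<L\le n^{1/20}.$$
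Let $\mathcal G$ be the set of products $m=pm_0$, where $p\in\mathcal P_L$ and $m_0$ is a product of one prime from each $\mathcal P_{d_j}$. Put
$$X=q^n,\quad s=\sum_jd_j,\quad r=L+s,\quad h=2s,\quad\rho=\lceil3L/4\rceil,\quad R=\lceil n^{1/40}\rceil,\quad w=Rs+L.$$

**Proposition 5.1.** *Let $n_1+n_2=n$ with $n_1,n_2\ge n^{1/5}$. Let $\alpha$ be the restriction of $\mu$ to $\mathcal M_{n_1}$, let $\beta:\mathcal M_{n_2}\to[-1,1]$, and put $\gamma=\alpha*\beta$. Then*
$$\sum_{z\in\mathcal M_{n-r}}\Bigl|\sum_{m\in\mathcal G}\gamma(mz+1)\Bigr|\ll Xn^{1/2}R^{-K/4}.$$

*Proof.* By Cauchy–Schwarz, it suffices to show that
$$\Sigma=\sum_z\Bigl(\sum_m\gamma(mz+1)\Bigr)^2\ll Xq^rnR^{-K/2}.$$
Call a quantity *negligible* if it is $O(Xq^rn^{-B})$ for every $B$. We have $\sum\gamma(N)^2\ll n^3X$, and a nonzero polynomial of degree $O(n)$ has $O(n^{K+1})$ divisors in $\mathcal G$. So the pairs $m,m'$ with a common factor contribute negligibly.

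For coprime $m,m'$, the equations $ab=m'z+1$ and $a'b'=mz+1$ have a common solution $z$ exactly when
$$\Delta:=mab-m'a'b'=m-m'.$$

Let $\mathbb T=\mathbb F_q((1/t))/\mathbb A$, with its Haar probability measure and standard character $\psi$. Let $\langle\xi\rangle$ be the distance from $\xi$ to $\mathbb A$. Define
$$\mathfrak M=\{\xi:\langle g\xi\rangle<q^{h-r-1}\text{ for some monic }g\text{ with }\deg g<h\},$$
$$\kappa_0(f)=\int_{\mathfrak M}\psi(\xi f)\,d\xi,\qquad\kappa(f)=1_{f=0}-\kappa_0(f).$$
Both functions are real and even, and $|\kappa_0|\le|\mathfrak M|\le q^{2h-r}$. Up to a negligible error, $\Sigma=\Sigma_0+\Sigma_1$. Here
$$\Sigma_1=\sum_{(m,m')=1}\ \sum_{\deg\Delta<r}\alpha(a)\beta(b)\alpha(a')\beta(b')\,\kappa(\Delta-m+m'),$$
and $\Sigma_0$ is the same sum with $\kappa_0$ in place of $\kappa$.

*The major arcs.* We may add to $\Sigma_0$ the terms with $p=p'$, which total $O(q^{2h+s}n^3X)$. Fix $m_0$, $m_0'$ and $\xi\in\mathfrak M$, with associated polynomial $g$, and put $\xi'=m_0\xi$. By Cauchy–Schwarz, $\Sigma_0$ is negligible once we know that
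$$\sum_I\Bigl|\sum_{pN\in I}\gamma(N)\psi(\xi'pN)\psi(-\xi'p)\Bigr|^2\ll Xq^{2L-4h}.\tag{5.1}$$
Here $I$ runs over the classes of $\mathcal M_{n+L}$ modulo polynomials of degree less than $L$.

The value $\psi(\xi'pN)$ depends only on $[pN]_{n+h}$, which takes at most $q^{2h}$ values on each $I$. Regard $\gamma$ as a function on $\mathcal S_{n+h}$. The left side of (5.1) is then at most $q^{2h}\|\mathcal C\gamma\|_2^2$, where $\mathcal C$ is convolution with $\sum_p\psi(-\xi'p)[p]_{n+h}$. This operator is normal, with eigenvalues $\sum_p\psi(-\xi'p)\chi(p)$.

The function $\psi(-\xi'p)$ is a combination of characters of $\mathcal S_h^\times$ whose coefficients have absolute sum at most $q^h$. By (3.1), the eigenvalue is therefore $O(nq^{h+L/2})$ unless $\chi$ factors through $\mathcal S_h^\times$. In that case it is at most $q^L$, and the corresponding component of $\gamma$ has squared norm
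$$q^{-n}\sum_{\sigma\in\mathcal S_h}\Bigl|\sum_{[N]_h=\sigma}\gamma(N)\Bigr|^2\ll Xq^{-6h}.$$
The last bound comes from fixing $b$ and applying Lemma 3.4 to the sum over $a$. Since $h=o(L)$, (5.1) follows.

*Removing thin lattices.* From now on we use only $|\alpha|,|\beta|\le1$, so by symmetry we may assume $n_1\le n_2$. Call $(p,a,b')$ *bad* if some nonzero $(v_1,v_2)\in\mathbb A^2$ satisfies
$$\deg v_1\le n_1+L-\rho,\qquad\deg(pav_2-b'v_1)<L-\rho.$$
Necessarily $v_1\ne0$, and we may take $v_1,v_2$ coprime. If $\deg v_1=j$, there are $O(q^{2j+n_2-n_1-L})$ choices of $(v_1,v_2)$ and $q^{L-\rho}$ values of $pav_2-b'v_1$. These leave $q^{n_1+L-j}$ choices of $pa$, and then $b'$ is determined. So there are $O(nXq^{L/2})$ bad triples.

We claim that the terms of $\Sigma_1$ with $(p,a,b')$ bad are negligible. Given $m,a,b'$, at most $q^r+|(ma,b')|$ pairs $(b,m'a')$ have $\deg\Delta<r$. Also $\sum_{m,a,b'}|(ma,b')|\ll nXq^r$. So the part coming from $\kappa_0$ is $\ll n^{O(1)}Xq^{2h+s+L/2}$.

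For the part with $\Delta=m-m'$, put $j=mav_2-b'm_0v_1$ and $j'=m'a'v_2-bm_0v_1$. Then
$$\Delta m_0v_1=jm'a'-j'ma.$$
It follows that $\deg j'<s+L-\rho$ and $m'\mid m_0v_1+j'a$. The polynomial $m_0v_1+j'a$ is not zero. Otherwise $ja'=j'a\ne0$, and then $a\mid j\Delta$, which is impossible by degrees. Hence there are $O(n^{K+1}q^{s+L/4})$ choices of $m'$.

Given $m,m',a,b'$, the equation $\Delta=m-m'$ determines $b$ and $a'$, because $(ma,m'b')$ divides $\Delta$ and so has degree less than $r$. The total is $\ll n^{O(1)}Xq^{2s+3L/4}$, which proves the claim. Let $\Sigma_2$ be the part of $\Sigma_1$ in which neither $(p,a,b')$ nor $(p',a',b)$ is bad.

*Padding.* Let $\mathcal D$ be the set of products of $R$ distinct primes from each $\mathcal P_{d_j}$. A *state* is a triple $(D,p,u)$ with $D\in\mathcal D$ and $u=(pDa,b')$, where $(p,a,b')$ is not bad. Give it the weight $\alpha(a)\beta(b')$.

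Say that $D,D'\in\mathcal D$ are *adjacent* if $D=Em_0$ and $D'=Em_0'$ with $m_0,m_0'$ coprime. Each $D$ has $R^K$ such divisors $E$. If $D,D'$ are adjacent, $p\ne p'$ and $\deg\det(u,u')<w$, define the matrix entry between two states to be
$$\kappa\Bigl(\frac{\det(u,u')-pD+p'D'}E\Bigr).\tag{5.2}$$
All other entries are zero. Since $\det(u,u')=E\Delta$, the quadratic form of this symmetric matrix at the weights equals $N_0\Sigma_2$, where $N_0=\prod_j\binom{|\mathcal P_{d_j}|-2}{R-1}$. There are at most $|\mathcal D|q^LX$ states, and
$$|\mathcal D|/N_0\ll q^sR^{-K}.\tag{5.3}$$

The condition $\deg\det(u,u')<w$ says that the slopes of $u$ and $u'$ are close, so it is an equivalence relation. Call its classes *cells*. The matrix is block diagonal, with one block $\mathcal K_{\mathfrak c}$ for each cell $\mathfrak c$. Given a cell, let $\sigma$ be the slope of one of its vectors, and put
$$\operatorname{ht}(x,y)=\max\bigl(\deg x-n_1-w,\ \deg(y-\sigma x)+n_1+1\bigr).$$
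The cell lies in $\mathcal B=\{v\in\mathbb A^2:\operatorname{ht}v\le0\}$.

By lattice reduction [7], every rank two sublattice of $\mathbb A^2$ has a basis $f_1,f_2$ with
$$\operatorname{ht}(if_1+jf_2)=\max(\deg i+\operatorname{ht}f_1,\ \deg j+\operatorname{ht}f_2),\qquad\operatorname{ht}f_1+\operatorname{ht}f_2=\deg\det(f_1,f_2)+1-w.$$
Take such a basis of $\mathbb A^2$, of determinant $1$. Write the heights of its vectors as $1-w_1,1-w_2$ and their first coordinates as $x_1,x_2$. In this basis,
$$\mathcal B=\{(i,j):\deg i<w_1,\ \deg j<w_2\},\qquad w_1+w_2=w+1.$$

Put $\Gamma_f=\{(i,j):f\mid ix_1+jx_2\}$. Call $D$ *good* if $(D,x_1,x_2)=1$ and $\Gamma_D$ has no nonzero vector of height at most $-\rho$. We have $\deg\det(u,v)\le w-1+\operatorname{ht}v$ for $u\in\mathcal B$. Hence every state of the cell has good $D$, as otherwise its triple would be bad. In particular $w_1,w_2\ge1$.

These definitions make sense for any $w_1,w_2\ge1$ with sum $w+1$ and any $x_1,x_2\in\mathbb A$. Let $\mathcal K$ be the matrix (5.2) on all triples $(D,p,u)$ with $D$ good, $p\in\mathcal P_L$ and $0\ne u\in\mathcal B\cap\Gamma_D$. There are at most $q^{2w+1}$ of these. Let $Y$ project onto the triples with $u\in\Gamma_p$ and $(p,x_1,x_2)=1$. Then $\mathcal K_{\mathfrak c}$ is a submatrix of $Y\mathcal KY$.

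**Lemma 5.2.** *If $(x_1,x_2)$ is uniform and independent modulo distinct primes, then $\mathbb E\|Y\mathcal KY\|^{2w}\le\Omega^{2w}$ for some $\Omega\asymp nR^{K/2}$.*

We postpone the proof and finish that of the proposition. For a cell we have $\deg x_i\le n_1+w+1-w_i$, which allows $q^{2n_1+w+3}$ pairs $(x_1,x_2)$. These pairs are exactly equidistributed modulo any polynomial of degree at most $n_1$. Each term in the expansion of $\operatorname{tr}(Y\mathcal KY)^{2w}$ depends only on $(x_1,x_2)$ modulo a polynomial of degree at most $2w^2\le n_1$. So the average of this trace is the same as in the setting of Lemma 5.2.

Given $w_1,w_2,x_1,x_2$, the pair of second coordinates of the basis is determined up to adding $f\cdot(x_1,x_2)$, where $\deg f\le n_2-n_1-w$. Thus at most $q^{n_2-n_1}$ cells share these data. As the traces are nonnegative,
$$\sum_{\mathfrak c}\|\mathcal K_{\mathfrak c}\|^{2w}\le Xq^{8w}\Omega^{2w}.$$
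The cells with $\|\mathcal K_{\mathfrak c}\|>q^{10}\Omega$ therefore contribute at most $X\Omega$ to the quadratic form. The others contribute at most $q^{10}\Omega|\mathcal D|q^LX$. By (5.3), $\Sigma_2\ll Xq^rnR^{-K/2}$. ∎

*Proof of Lemma 5.2.* Condition on $(x_1,x_2)$ modulo all primes of degrees $d_1,\dots,d_K$. This fixes $\mathcal K$. Put $\delta=q^{-L}$. For a line $\lambda$ in $(\mathbb A/p)^2$, let $Y_{p,\lambda}$ project onto the triples with prime $p$ and $u\bmod p\in\lambda$. We first prove that
$$\delta\|\mathcal K\|\ll1,\qquad\delta\|Y_{p,\lambda}\mathcal K\|^2\ll R^K,\qquad\|Y_{p,\lambda}\mathcal KY_{p',\lambda'}\|\ll1.\tag{5.4}$$

Suppose $D=Em_0$ is good. In a reduced basis of $\Gamma_E$ of determinant $E$, the set $\mathcal B\cap\Gamma_E$ is $\{\deg i<r_1,\ \deg j<r_2\}$, where $r_1+r_2=r+1$ and, say, $r_1\le r_2$. Since $m_0\Gamma_E\subset\Gamma_D$, we have $r_2\le\rho+s$, and hence $r_1\ge L/4$.

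Consider the part of $\mathcal K$ with a given $E$, and index it by pairs $(m,u)$. By inclusion–exclusion we may drop the condition $(m,m')=1$, at the cost of a factor $2^{K+1}$ in the norm. The entries are then
$$\int_{\mathbb T\setminus\mathfrak M}\psi(\xi(ij'-ji'))\,\psi(\xi(m'-m))\,d\xi.$$
By Parseval's identity in $m$ and $m'$, the norm is at most the supremum over $\xi\notin\mathfrak M$ of the norm of the matrix $(\psi(\xi(ij'-ji')))$. That norm equals $q^{r_2+k}$, where $k$ is the dimension of $\{i:\deg i<r_1,\ \langle i\xi\rangle<q^{-r_2}\}$.

Any two elements of this space give the same rational approximation to $\xi$, because $r_1\le r_2$. So if $k\ge1$, the space consists of the multiples $fg$, $\deg f<k$, of a single monic $g$. If $k>r_1-h$, then $\deg g<h$ and $\langle g\xi\rangle<q^{-r_2-k+1}\le q^{h-r-1}$, which puts $\xi$ in $\mathfrak M$. Hence $k\le r_1-h$. Each triple is involved in $R^K$ values of $E$, so $\|\mathcal K\|\ll R^Kq^{r-h}$. This gives the first bound in (5.4).

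For the other two bounds we apply Schur's test separately to the two parts of $\kappa$. For $\kappa_0$, the absolute row sums are at most $R^Kq^{s+L+2h+1}\le q^{6L/5}$. A line modulo $p$ contains at most $q^{r_2}$ points of $\mathcal B\cap\Gamma_E$. So the row sums restricted to the range of one $Y_{p,\lambda}$ are at most $R^Kq^{s+r_2+2h-r}\le q^{-L/5}$.

The other part is the adjacency matrix of the relation $\det(u,u')=pD-p'D'$. Fix $(D,p,u)$ and $D'=Em_0'$, and let $v$ be the difference of two solutions $u'$. For $\ell\mid m_0'$, both $u'$ and $v$ lie on the line $\Gamma_\ell$ modulo $\ell$, while $\det(u,u')\not\equiv0$ and $\det(u,v)\equiv0$. So $v\in m_0'\Gamma_E$, which leaves $q^{r+1-2s}$ possibilities. Summing over $D'$, the row sums are at most $R^Kq^{L+1}$.

Next suppose that $(D_1,p,u_1)$ and $(D_2,p,u_2)$ are both neighbors of $(D',p',u')$, with $u_1,u_2$ on the same line modulo $p$. The same reasoning shows that $p$ divides $u_1-u_2$. Then $(u_1-u_2)/p$ lies in $\Gamma_{(D_1,D_2)}$. Multiplying by $D_1/(D_1,D_2)$ gives a vector of $\Gamma_{D_1}$ of height at most $2s-L\le-\rho$. As $D_1$ is good, $u_1=u_2$, and hence $D_1=D_2$. The restricted row sums are thus at most $1$, and (5.4) follows.

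Now write $Y=\sum_pY_p$. The $Y_p$ are independent, and each is zero or one of the $Y_{p,\lambda}$. Goodness of $D$ prevents $u\equiv0\pmod p$, so each triple is retained with probability at most $\delta$.

We use the matrix Chernoff bound [15] in the following form. If $A_i$ are independent positive semidefinite $N\times N$ matrices with $\|A_i\|\le a$, then $\|\sum A_i\|\le e^2\|\sum\mathbb EA_i\|+na$ outside an event of probability $Ne^{-n}$. Let $Y'$ be the sum of the $Y_p$ over some subset of $\mathcal P_L$. For a fixed matrix $F$, the bound applied to $F^*Y_pF$ gives
$$\|Y'F\|^2\le e^2\delta\|F\|^2+n\max_{p,\lambda}\|Y_{p,\lambda}F\|^2\tag{5.5}$$
outside an event of probability $q^{2w+1}e^{-n}$. The same holds for $Y''=Y-Y'$, which is independent of $Y'$.

Apply (5.5) to $Y''$ with $F=\mathcal K$ and with each $F=\mathcal KY_{p,\lambda}$, and then to $Y'$ with $F=\mathcal KY''$. By (5.4),
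$$\|Y'\mathcal KY''\|^2\ll n^2R^K$$
outside an event of probability $q^{O(w)}e^{-n}$. On that event the norm is at most $q^{2w+1}$, which is harmless as $w^2=o(n)$. Finally, the blocks of $\mathcal K$ with $p=p'$ vanish, so $Y\mathcal KY$ is the average of $4Y'\mathcal KY''$ over all subsets. The lemma follows by convexity. ∎

## 6. Proof of Theorem 1.4

Given an integer $B\ge1$, put $K=1000(B+1)$ and $\eta=1/(500(K+1))$. Consider the disjoint ranges
$$I_0=(n^{1/40},n^{1/20}],\qquad I_j=(n^{j\eta},n^{(j+1)\eta}]\quad(1\le j\le K),\qquad I_{K+1}=(n^{1/4},n^{1/2}].$$
Call a polynomial *marked* if it has a prime factor with degree in each range. Put
$$\mathfrak S(N)=\prod_{\ell\mid N}\frac{|\ell|}{|\ell|-1}\prod_{\ell\nmid N}\Bigl(1-\frac1{(|\ell|-1)^2}\Bigr)=\sum_{f\mid N}\mathfrak s(f).\tag{6.1}$$
Expanding the product shows that $0\le\mathfrak s(f)\ll|f|^{-1/2}$ and $\sum_f\mathfrak s(f)/|f|=1$.

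**Proposition 6.1.** *Let $F$ take values in $[0,1]$ and depend only on the set of prime factors of degree greater than $\sqrt n$. Then*
$$\sum_{N\in\mathcal M_n\ \mathrm{marked}}F(N)\bigl(\Lambda(N+1)-\mathfrak S(N)\bigr)\ll q^nn^{-B}.$$

*Proof.* Put $U=n^{1/5}$, and let subscripts restrict degrees. On $\mathcal M_n$, Vaughan's identity reads
$$\Lambda=\lambda*1+\mu_{>U}*(\Lambda_{>U}*1),\qquad\lambda(g)=\mu_{\le U}(g)(n-\deg g)-(\mu_{\le U}*\Lambda_{\le U})(g).$$

Let $\omega_j(z)$ count the prime factors of $z$ with degree in $I_j$. We have
$$1_{\omega_j(N)\ge1}=\sum_{\ell z=N,\ \deg\ell\in I_j}\frac1{1+\omega_j(z)}\tag{6.2}$$
unless $N$ is divisible by the square of such a prime. Both sides always lie in $[0,1]$. The exceptions have density $O(q^{-\inf I_j})$, which is negligible in both uses below.

For the second term of Vaughan's identity, use (6.2) for $0\le j\le K$. Since $F(mz)=F(z)$, we may fix all degrees and apply Proposition 5.1 with $\beta=(\Lambda_{>U}*1)/n$. The total is $\ll q^nn^{4+K/500}R^{-K/4}\ll q^nn^{-B}$.

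For the first term, use (6.2) for $j=K+1$. By (3.1), the prime $\ell$ is equidistributed modulo every $g$ of degree at most $2U$, with relative error $O(q^{-n^{1/4}/3})$. So we may replace $(\lambda*1)(N+1)$ by
$$\sum_{(g,N)=1}\lambda(g)/\varphi(g).\tag{6.3}$$

For $f=1$, or $f$ a prime power coprime to $N$, write
$$\sum_{(g,N)=1}\frac{\mu(g)\varphi(f)}{\varphi(fg)}u^{\deg g}=(1-u)E_f(u).$$
The Euler product shows that $E_f$ is analytic for $|u|\le q^{1/10}$. There it is $\ll\exp(C\sum_{\ell\mid N}|\ell|^{-9/10})\le\exp(O(n^{1/10}))$. Truncating at degree $U$ therefore changes the series and its derivative at $u=1$ by $O(q^{-U/20})$. Each series vanishes at $u=1$. So (6.3) equals $E_1(1)+O(n^{-B})$, and $E_1(1)=\mathfrak S(N)$. ∎

To prove Theorem 1.4, take $B=1$ and $F(N)=\prod_{Q\mid N}(1-v(Q))$. By Lemmas 3.1 and 3.2(b), a proportion $O(n^{-\eta})$ of $\mathcal M_n$ is unmarked, and the same is true of the polynomials $P-1$. Also $\mathfrak S(N)\ll\log n$. Hence Proposition 6.1 and (6.1) give
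$$\mathbb E_nF(P-1)=\sum_{\deg f\le n^{1/8}}\frac{\mathfrak s(f)}{|f|}\,\mathbb E_{N\in\mathcal M_{n-\deg f}}F(N)+O(n^{-\eta/2}).$$

For $n-n^{1/8}\le n'\le n$, expanding the product gives
$$\mathbb E_{N\in\mathcal M_{n'}}F(N)=\sum_j\frac{(-1)^j}{j!}\sum_{\substack{Q_1,\dots,Q_j\text{ distinct}\\ \sum\deg Q_i\le n'}}\prod_i\frac{v(Q_i)}{|Q_i|}.$$
The standard formula for the Poisson–Dirichlet correlation functions gives
$$\mathbb E\prod_i(1-\bar v(xG_i))=\sum_j\frac{(-1)^j}{j!}\int_{y_1+\dots+y_j<x}\prod_i\bar v(y_i)\frac{dy_i}{y_i}.$$
In both series the $j$th term is at most $(1+\frac14\log n)^j/j!$ in absolute value. Passing from sums to integrals costs a relative error $O(n^{-3/4})$ in each variable, and repeated primes are negligible. Where the two constraints disagree, the last variable is confined to an interval of length $O(j+n^{1/8})$. So the two series differ by $O(n^{-1/4})$. This proves the theorem with $c=\eta/2$. ∎

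## 7. A sharper bound for long chains

The exponent $C_0$ in Proposition 4.1 is too large for our purposes. We now replace it by nearly the value predicted by the branching random walk.

**Proposition 7.1.** *Let $1\le\beta\le3/2$ and $\theta>e^\beta$. If $q$ is large in terms of $\beta$ and $\theta$, then $u_k(n)\ll n^\theta e^{-\beta k}$ for all $n$ and $k$.*

*Proof.* Fix $0<\varepsilon<1/10$, an integer $B\ge3C_0+2$, and $j=3B$. We claim that for large $n=d+r$ and every $\mathcal Q\subset\mathcal P_d$,
$$q^{-d}\sum_{Q\in\mathcal Q}\nu_r(Q)\le\kappa_rq^{-d}|\mathcal Q|+O(n^{-B}),\tag{7.1}$$
where
$$\kappa_r=\begin{cases}jq^{-r}+n^{-1/2},&r\le n^{1/4},\\ C/n,&n^{1/4}<r<\varepsilon n\ \text{ or }\ d\le\varepsilon n,\\(1+\varepsilon)/n,&\text{otherwise.}\end{cases}$$

For $r\le n^{1/4}$, Lemma 3.2(c) shows that $\binom{q^r\nu_r(x)}j$ has mean $O((q^r\log n/n)^j)$ over $x\in\mathcal M_d$. So $\nu_r(x)>\kappa_r$ for a proportion $O((n^{-1/2}\log n)^j)$ of $x$. For $n^{1/4}<r<\varepsilon n$, use Lemma 3.3 with $x$ uniform in $\mathcal M_d$ and $y=d/8$. For $d\le\varepsilon n$, use Lemma 3.2(a).

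In the last range, the $m$ for which $mQ$ is unmarked contribute $o(1/n)$ to $\nu_r(Q)$, by Lemma 3.2(b). For the others, apply Proposition 6.1 with $F(N)=\varepsilon\,|\{Q\in\mathcal Q:Q\mid N\}|$. By (6.1), the mean of $\mathfrak S(mQ)$ over $m$ is at most $1+o(1)$. This proves (7.1).

Let $U_k(n)=q^{-n}|\{P\in\mathcal P_n:H(P)\ge k\}|$. We prove by induction on $n$ that $U_k(n)\le Wn^{\theta-1}e^{-\beta k}$ for all $k$, where $W$ is a large constant. The cases of bounded $n$ and of $k=0$ are trivial, and Proposition 4.1 covers $k\ge2C_0\log n$.

Otherwise $e^{-\beta k}\ge n^{-3C_0}$. A prime of height at least $k$ has a child of height at least $k-1$. So (7.1) and the inductive hypothesis give
$$U_k(n)\le Wn^{\theta-1}e^{-\beta k}\cdot e^\beta\Bigl(\frac{1+\varepsilon}\theta+2C\varepsilon+\frac{2j}q+o(1)\Bigr).$$
For small $\varepsilon$ and large $q$, the last two factors have product less than $1$. ∎

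## 8. Proof of Theorem 1.1

For $f:\mathbb R\to[0,1]$, define $\mathcal Tf(\tau)=1-\mathbb E\prod_i(1-f(\tau+\log G_i))$. Then
$$\mathcal T^kf(\tau)=1-\mathbb E\prod_{|v|=k}\bigl(1-f(\tau-S(v))\bigr).$$
This is the probability that some particle of generation $k$ is selected, if each $v$ is selected independently with probability $f(\tau-S(v))$. Hence $\mathcal T$ is monotone, and
$$|\mathcal T^kf-\mathcal T^kg|\le\mathcal T^k|f-g|,\qquad\mathcal Tf(\tau)\le\int_{-\infty}^\tau f.\tag{8.1}$$
The second bound holds because the points $-\log G_i$ have Lebesgue intensity on $(0,\infty)$.

We need two results of Madaule [8]. They apply to $V(v)=eS(v)-|v|$, which is nonlattice and in the boundary case. His moment conditions follow from $\sum G_i=1$.

- For $\beta>1$, $k\ge2$ and $x\ge1$, we have $\mathbb P\{k^{3\beta/2}\sum_{|v|=k}e^{-\beta V(v)}\ge e^{\beta x}\}\ll_\beta(1+x)e^{-x}$.
- The points $V(v)-\frac32\log k+\log Z$, $|v|=k$, converge jointly with $Z$ to a process independent of $Z$. It is a Poisson process of intensity proportional to $e^x\,dx$, with each atom replaced by an independent translated copy of a point process on $[0,\infty)$.

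Put $\Phi(y)=1-\mathbb Ee^{-yZ}$.

**Lemma 8.1.** *(a) For $\gamma>e$, $k\ge0$ and real $z$,*
$$\mathbb E\min\Bigl(1,\sum_{|v|=k}e^{\gamma(b_k-z-S(v))}\Bigr)\ll(1+z_+)e^{-ez}.$$

*(b) Let $f$ be a step function with locally finitely many jumps that vanishes on $(-\infty,0]$. There is $\Theta(f)\in[0,\infty)$ such that $\mathcal T^kf(b_k-z)\to\Phi(\Theta(f)e^{-ez})$, locally uniformly in $z$. Moreover, $\Theta(\frac121_{(0,\infty)})>0$.*

*Proof.* For (a), integrate the tail bound with $\beta=\gamma/e$; the cases $k\le1$ are trivial. For (b), only particles with $S(v)<b_k-z$ matter. The sequence $M_k-b_k$ is tight, and the limit process has no fixed atoms. We may therefore pass to the limit and use the exponential formula for Poisson processes. ∎

Put $f_k(\tau)=u_k(\lceil e^\tau\rceil)$. This is nonincreasing in $k$, and it vanishes for $\tau\le0$ when $k\ge1$.

Given $\tau>0$, let $n=\lceil e^\tau\rceil$, and let $f_k^*$ be $f_k$ with the degrees up to $n^{3/4}$ set to zero. Apply Theorem 1.4 with $x=e^\tau$, taking for $v$ the indicator of the primes with $n^{3/4}<\deg Q<n$ and $H(Q)\ge k$. The chance that some $xG_i$ exceeds $n-1$ is $O(1/n)$. Children of small degree are handled by Lemma 3.2(a). We obtain
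$$-O(e^{-c\tau})\le f_{k+1}(\tau)-\mathcal Tf_k^*(\tau)\le O\Bigl(e^{-c\tau}+\sum_{d\le n^{3/4}}\frac{u_k(d)}d\Bigr).\tag{8.2}$$

Now set $\beta=1+c/10$ and $\theta=e^\beta+c^2/100$. Let $q_0$ be large enough for Proposition 7.1 with these absolute values. The next lemma shows that the errors in (8.2) do not accumulate.

**Lemma 8.2.** *There is $c_1>0$ such that, for $1\le J\le k$ and real $z$,*
$$\bigl|f_k-\mathcal T^{k-J}f_J\bigr|(b_k-z)\ll(1+z_+)e^{-ez-c_1J}.$$

*Proof.* For $j\ge1$ let $\varepsilon_j=|f_{j+1}-\mathcal Tf_j|$, which vanishes for $\tau\le0$. For $\tau>0$, Proposition 7.1, (8.1) and (8.2) give
$$\varepsilon_j(\tau)\ll\min(e^{-c\tau},e^{\theta\tau-\beta j})+e^{3\theta\tau/4-\beta j}.$$
Our choices ensure that $\theta-(\beta-1)c<e\beta$ and $3\theta/4<e$. Bound the minimum by the geometric mean with weights $1-\alpha$ and $\alpha$, where $\alpha$ is slightly larger than $1/\beta$. This yields $\varepsilon_j(\tau)\ll e^{e\tau-\alpha\beta j}$. Since $\alpha\beta>1$, there are $\gamma>e$ and $\lambda>1/e$ such that, for all $\tau$,
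$$\varepsilon_j(\tau)\ll e^{\gamma(\tau-\lambda j)}.$$

By (8.1) and telescoping,
$$|f_k-\mathcal T^{k-J}f_J|\le\sum_{j=J}^{k-1}\mathcal T^{k-j-1}\varepsilon_j.$$
Write $b_k-z-\lambda j=b_{k-j-1}-z_j$. Then $z_j\ge z+(\lambda-1/e)j-O(\log(j+1))$. By Lemma 8.1(a), the $j$th term at $b_k-z$ is $\ll(1+(z_j)_+)e^{-ez_j}$. Summing over $j$ completes the proof. ∎

Take $J=1$ and use $f_1(\tau)\le e^{\gamma\tau}$ in Lemma 8.1(a). For $k\ge1$ this gives
$$f_k(b_k-z)\ll(1+z_+)e^{-ez}.\tag{8.3}$$

We also need a rough bound in the other direction.

**Lemma 8.3.** *For each $\varepsilon>0$ we have $f_k(\tau)\ge1/2$ whenever $\tau\ge(1/e+\varepsilon)k+O_\varepsilon(1)$.*

*Proof.* By [1], $M_r/r\to1/e$ in probability. Apply this to the subtrees of the first three children of the root. We find an $r$ such that $\mathcal T^r(\frac121_{[0,\infty)})(L)\ge3/4$, where $L=(1/e+\varepsilon)r$.

Suppose $f_k\ge1/2$ on $[\tau_0,\infty)$, with $\tau_0$ large, and let $\tau\ge\tau_0+L$. The functions $g_i=\mathcal T^i(\frac121_{[\tau-L,\infty)})$ vanish below $\tau-L$. Use the lower bound in (8.2), comparing $f_{k+i}^*$ with $\min(f_{k+i},g_i)$, and then use (8.1). By induction on $i\le r$, we get $f_{k+i}\ge g_i-O_\varepsilon(e^{-c\tau_0})$ on $[\tau-L,\tau]$. So $f_{k+r}\ge1/2$ on $[\tau_0+L,\infty)$. Now iterate, starting from $f_0=1$, and use monotonicity in $k$. ∎

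Put $\Theta_J=e^J\Theta(f_J)$. Since $b_k-b_{k-J}\to J/e$, Lemmas 8.1(b) and 8.2 give
$$\limsup_{k\to\infty}\bigl|f_k(b_k-z)-\Phi(\Theta_Je^{-ez})\bigr|\ll(1+z_+)e^{-ez-c_1J}.\tag{8.4}$$
The function $\Phi$ is continuous and strictly increasing, so $\Theta_J$ tends to a limit $\Theta\in[0,\infty]$. Moreover, locally uniformly in $z$,
$$f_k(b_k-z)\to\Phi(\Theta e^{-ez}).\tag{8.5}$$

By (8.3), $\Theta<\infty$. To see that $\Theta>0$, fix $\varepsilon<c_1/e$. Lemmas 8.3 and 8.1(b) give $\Theta_J\gg_\varepsilon e^{-e\varepsilon J}$. Take $z=-\varepsilon J$ in (8.4). The term $\Phi(\Theta_Je^{e\varepsilon J})$ stays bounded below, while the right side tends to zero as $J\to\infty$. So the limit in (8.5) is not identically zero.

Finally, define $z$ by $b_k-z=\log n$. If $k-a_n$ is bounded, then $ez=k-a_n+\frac32+o(1)$. So (8.5) gives Theorem 1.1 in this range, with $c_q=e^{-3/2}\Theta$. Uniformity in $k$ follows from monotonicity. ∎

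## 9. Proof of Theorem 1.2

If $k\ge a_n+z$, then $e(b_k-\log n)\ge z-O(1)$. The first estimate is therefore a consequence of (8.3).

For the second, (8.5) and monotonicity in $k$ provide an $x_0$ such that $f_k(\tau)\ge1/2$ for all $k\ge0$ and $\tau\ge b_k+x_0$. We may assume that $z$ is large and at most $a_n$. Put
$$k=\lfloor a_n-z\rfloor,\qquad\tau=\log n,\qquad x=z/15.$$
Then $x\le\tau/5$ and $\tau-x\ge b_k+x_0$, so $f_k^*\ge1/2$ on $[\tau-x,\tau]$. By (8.2),
$$\mathbb P_n\{H(P)\le k\}=1-f_{k+1}(\tau)\le\mathbb E\,2^{-|\{i:\,-\log G_i\le x\}|}+O(e^{-c\tau}).$$
The variable $-\log G_i$ is a sum of $i$ independent standard exponentials, so it exceeds $x$ with probability at most $2^ie^{-x/2}$. Applying this for $i\le x/4$ shows that the expectation is $O(2^{-x/4})$. Since $\tau\ge z/e$, the theorem follows. ∎

## References

[1] L. Addario-Berry and K. Ford, Poisson–Dirichlet branching random walks, *Ann. Appl. Probab.* 23 (2013), 283–307.

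[2] E. Aïdékon, Convergence in law of the minimum of a branching random walk, *Ann. Probab.* 41 (2013).

[3] J. C. Andrade, L. Bary-Soroker and Z. Rudnick, Shifted convolution and the Titchmarsh divisor problem over $\mathbb F_q[t]$, arXiv:1407.2076.

[4] K. Ford, S. V. Konyagin and F. Luca, Prime chains and Pratt trees, *Geom. Funct. Anal.* 20 (2010).

[5] O. Gorodetsky, Mean values of arithmetic functions in short intervals and in arithmetic progressions in the large-degree limit, arXiv:1810.00483.

[6] H. A. Helfgott and M. Radziwiłł, Expansion, divisibility and parity, preprint (2021).

[7] A. K. Lenstra, Factoring multivariate polynomials over finite fields, *J. Comput. System Sci.* 30 (1985), Section 1.

[8] T. Madaule, Convergence in law for the branching random walk seen from its tip, *J. Theoret. Probab.* 30 (2017); arXiv:1107.2543, Theorem 1.1 and Proposition 2.1.

[9] OpenAI, The Poisson–Dirichlet law for prime predecessors; and Weighted dilation graphs, smooth shifted primes and totient fibers, preprints (2026), github.com/openai/math.

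[10] C. Pilatte, Improved bounds for the two-point logarithmic Chowla conjecture, preprint (2023).

[11] W. Sawin, Square-root cancellation for sums of factorization functions over squarefree progressions in $\mathbb F_q[t]$, preprint (2021).

[12] W. Sawin and M. Shusterman, On the Chowla and twin primes conjectures over $\mathbb F_q[T]$, *Ann. of Math.* 196 (2022).

[13] T. Tao, The logarithmically averaged Chowla and Elliott conjectures for two-point correlations, *Forum Math. Pi* 4 (2016).

[14] J. A. Tropp, Norms of random submatrices and sparse approximation, *C. R. Math. Acad. Sci. Paris* 346 (2008).

[15] J. A. Tropp, User-friendly tail bounds for sums of random matrices, *Found. Comput. Math.* 12 (2012), Theorem 1.1.
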